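\documentclass{amsart}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\LL}{\mathbb L}
\newcommand{\DD}{\mathbb D}
\newcommand{\Gh}{\widehat{\mathbb G}}
\renewcommand{\O}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\Si}{\mathrm S}
\newcommand{\et}{\mathrm{\acute et}}
\newcommand{\zc}{\mathrm{zc}}
\newcommand{\coh}{\mathrm{coh}}
\newcommand{\tf}{[\tfrac1p]}
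\newcommand{\cten}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HT}{HT}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title{The $p$-adic Simpson functor for perverse sheaves on rigid spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth rigid space over a complete algebraically closed extension of $\Q_p$. We extend the $p$-adic Simpson functor from local systems to all Zariski-constructible $\Q_p$-complexes on $X$. The extension takes values in coherent complexes on the cotangent bundle, twisted by the Simpson gerbe. It commutes with proper pushforward and with duality, and it sends perverse sheaves to Cohen--Macaulay sheaves with Lagrangian support. We make no assumption on monodromy, reduction or the size of Higgs fields, and nothing has to descend to a discretely valued field. For projective $X$, the resulting Lagrangian cycle is algebraic and degenerates to the characteristic cycle.
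\end{abstract}

\maketitle

\section{Introduction}

\subsection{Higgs sheaves attached to constructible sheaves}
Let $C$ be a complete algebraically closed extension of $\Q_p$, and let $X$ be a quasi-compact separated smooth rigid space of dimension $d$ over $C$. Non-abelian $p$-adic Hodge theory, which goes back to Faltings \cite{Fal}, studies a local system $\LL$ on $X$ through the v-vector bundle $\LL\otimes\O$. Ansch\"utz--Heuer--Le Bras \cite{AHLB} asked for a description of all perfect complexes on $X_v$ by \'etale data, and they related the small ones to Higgs complexes in the case of good reduction. For smooth spaces there is now an answer, by work of Bhatt--Zhang \cite[\S4]{Bha26} and of Ansch\"utz--Le Bras--Rodr\'iguez Camargo--Scholze \cite{ALRS,RC26}. Perfect complexes on $X_v$ are Higgs complexes twisted by a canonical gerbe $\PP_X$ on $T^*X$, the \emph{Simpson gerbe}.

One leaves this framework as soon as one pushes a local system forward along a morphism with singular fibres. The result is a Zariski-constructible complex $F$, and $F\otimes\O$ is in general not perfect. Over the complex numbers, the passage from local systems to perverse sheaves is made by Saito's Hodge modules \cite{Sai} and by the twistor $\mathcal D$-modules of Sabbah and Mochizuki \cite{Sab,Moc}. Their Dolbeault realisations are coherent sheaves on the cotangent bundle. This suggests:

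\begin{question}\label{q}
Does every constructible $p$-adic complex on $X$ have an associated Higgs complex, compatibly with direct images, duality and perversity?
\end{question}

We show that it does. Let $D^b_\zc(X,\Q_p)$ be the category of Zariski-constructible complexes of Bhatt--Hansen \cite{BH}. Let $D^b_\coh(T^*X,\PP_X)$ be the category of bounded coherent $\PP_X$-twisted complexes on the analytic cotangent bundle. A proper morphism $f\colon Z\to X$ of smooth rigid spaces gives a correspondence
\[
T^*Z\xleftarrow{\ df\ }Z\times_XT^*X\xrightarrow{\ q\ }T^*X
\]
with $df^*\PP_Z=q^*\PP_X$, and hence a Higgs direct image $f_+:=Rq_*\circ Ldf^*$. The duality functor on the Higgs side is $\DD M:=R\mathcal Hom(\iota^*M,\omega_X\otimes\O_{T^*X})[d]$, where $\iota$ is multiplication by $-1$ on $T^*X$.

\begin{theorem}\label{t:A}
There is a canonical exact functor
\[
\Si_X\colon D^b_\zc(X,\Q_p)\longrightarrow D^b_\coh(T^*X,\PP_X),
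\]
compatible with restriction to open subspaces, with the following properties.
\begin{enumerate}
\item Let $\LL$ be a local system. Near each classical point of $T^*X$, the object $\Si_X(\LL[d])$ is isomorphic to the spectral sheaf of the Higgs bundle attached to $\LL$ by the local $p$-adic Simpson correspondence.
\item For every proper morphism $f\colon Z\to X$ with $Z$ smooth, $\Si_X\circ Rf_*\cong f_+\circ\Si_Z$.
\item If $\DD$ also denotes Verdier duality, then $\Si_X\circ\DD\cong\DD\circ\Si_X$.
\end{enumerate}
\end{theorem}

Our main result is that $\Si_X$ turns perversity into the property of being a sheaf.

\begin{theorem}\label{t:B}
The functor $\Si_X$ is conservative, and it is t-exact for the perverse t-structure on the source and the standard t-structure on the target. In particular, it restricts to an exact faithful functor
\[
\mathrm{Perv}(X,\Q_p)\longrightarrow\mathrm{Coh}(T^*X,\PP_X).
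\]
For a non-zero perverse sheaf $F$, the sheaf $\Si_X(F)$ is Cohen--Macaulay of dimension $d$, and its support is Lagrangian.
\end{theorem}

The sheaf $F$ need not be semisimple or of geometric origin, and its local monodromy need not be quasi-unipotent. The construction uses no formal model, no lift of $X$ and no exponential.

\subsection{Cohomological consequences}
The first part of the next statement is the analogue of the strictness theorem for direct images of Hodge modules. Here it holds for all proper morphisms, without a projectivity or K\"ahler hypothesis. The second part is a Dolbeault comparison theorem with constructible coefficients.

\begin{corollary}\label{c:C}
\begin{enumerate}
\item For $f\colon Z\to X$ as above and $G\in D^b_\zc(Z,\Q_p)$, we have
\[
\mathcal H^i(f_+\Si_Z(G))\cong\Si_X({}^p\mathcal H^i(Rf_*G)).
\]
Each of these sheaves is zero or Cohen--Macaulay with Lagrangian support.
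\item Let $X$ be proper. Let $\chi$ be the rank one local system given by a $\Z_p^m$-torsor on $X$ and a continuous character $\Z_p^m\to1+\mathfrak m_C$, and let $-\xi\in H^0(X,\Omega^1_X)$ be its Higgs field. Then $\chi$ trivialises $\xi^*\PP_X$, and
\[
R\Gamma(X,F\otimes\chi)\cong R\Gamma(X,L\xi^*\Si_X(F)).
\]
If $F$ is perverse and $\xi^{-1}(\supp\Si_X(F))$ has dimension $\le k$, then $H^i(X,F\otimes\chi)=0$ for $|i|>k$.
\end{enumerate}
\end{corollary}

\subsection{The spectral cycle}
The \emph{spectral cycle} $\Lambda(F)$ is the $d$-dimensional cycle on $T^*X$ defined by $\Si_X(F)$. For a local system, it carries the same information as the Hitchin invariant. It is usually not conic, but its behaviour at infinity is topological. We normalise characteristic cycles so that they are effective for perverse sheaves.

\begin{theorem}\label{t:D}
Let $X$ be a smooth projective variety over $C$ and let $F\in D^b_c(X,\Q_p)$. Then $\Lambda(F)$ is an algebraic cycle, and
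\[
\lim_{t\to0}\,t\cdot\Lambda(F)=\CC(F),
\]
where $t$ acts by scaling the fibres of $T^*X$. In particular, a perverse sheaf $F$ is a shifted local system if and only if the support of $\Si_X(F)$ is finite over $X$.
\end{theorem}

For instance, let $F$ be the perverse extension by zero of a Kummer local system of rank one on the punctured disc, with monodromy $\lambda\in1+p^4\Z_p$. In coordinates $(x,\xi\,dx)$, its spectral cycle is the curve $x\xi=\log\lambda$. Under scaling, this degenerates to the union of the zero section and the cotangent fibre at the puncture.

\subsection{Relation to previous work}
\begin{enumerate}
\item The closest result is the Riemann--Hilbert functor of Bhatt--Lurie, announced in \cite[\S5]{Bha21}. With $\Q_p$-coefficients, it attaches filtered $\mathcal D$-modules, and hence graded Higgs sheaves, to constructible complexes on varieties over a $p$-adic field. As in \cite{LZ,DLLZ}, the sheaves there carry an arithmetic Galois action, and the Higgs sheaves have conic support. Theorems \ref{t:A} and \ref{t:B} are modelled on that theory, but they concern arbitrary sheaves over $C$.
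\item The idea of studying $F\otimes\O^+/p$ as an almost coherent sheaf is also due to Bhatt--Lurie. We use it in the form proved by Zavyalov \cite{Zav}.
\item The Simpson gerbe is due to Bhatt--Zhang. We describe it through Heuer's theory of v-line bundles \cite{Heu22}, and we do not need a comparison with other constructions. For vector bundles on proper spaces, Heuer \cite{Heu25} has obtained an untwisted correspondence after making choices.
\item Section \ref{s:snc} uses Faltings' decompletion method \cite{Fal,AGT} in a logarithmic setting, as in \cite{DLLZ,RC22}. The isotropy of the spectral variety of a local system is an instance of Gabber's involutivity principle \cite{Gab}. It is closely related to the quantisation of the Simpson equivalence announced by Bhatt--Heuer--Petrov--Vologodsky, see \cite{Bha26}.
\item On charts, $\Si_X$ is a localised version of the Mellin transform of Gabber--Loeser \cite{GL}. The functor $f_+$ is the one that Laumon \cite{Lau} found for graded $\mathcal D$-modules.
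\end{enumerate}

\subsection{Outlook}
Like its complex counterpart, $\Si_X$ is not full: a skyscraper sheaf at $x$ is sent to the structure sheaf of $T_x^*X$, which has many endomorphisms. One may hope to recover fullness from a deformation over $B_{\mathrm{dR}}^+$ or from growth conditions at infinity. We do not pursue this, and we do not describe the essential image.

\subsection{Plan of the paper}
In \S\ref{s:constr} we construct $\Si_X$ and treat direct images. The main observation is that $\PP_X$ is covered by bounded families of characters, and that such a family is trivial modulo some pseudo-uniformiser, however large its Higgs fields are. This reduces finiteness to a question modulo $p$. Modulo that pseudo-uniformiser our complexes are pulled back from $X$, so the reduction does not show that supports are Lagrangian. For this we compute $\Si_X$ along a normal crossings divisor in \S\ref{s:snc}, and we use the first order lift of a local system to $B_{\mathrm{dR}}^+$. Duality and t-exactness follow in \S\ref{s:exact}. Theorem \ref{t:D} is proved in \S\ref{s:cycle}.

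\subsection{Notations}\label{s:not}
\begin{enumerate}
\item Rigid spaces are separated and defined over $C$. For a reduced affinoid $\Spa(R)$ we put $R^+:=R^\circ$. Almost mathematics refers to $\mathfrak m_C\subset\O_C$. We fix a compatible system of primitive roots of unity $\zeta_m$ and omit Tate twists. Derived categories are stable $\infty$-categories.
\item We write $\nu\colon X_v\to X_\et$. For smooth $X$ we have $R^i\nu_*\O=\Omega^i_X$ by \cite[Proposition 3.23]{Sch13}.
\item An object $F\in D^b_\zc(X,\Z_p)$ is a compatible system of complexes $F_n\in D^b_\zc(X,\Z/p^n)$, and $D^b_\zc(X,\Q_p)$ is the isogeny category. We use the following results of \cite[\S\S3--4]{BH}. These categories are stable under proper pushforward and under $\DD=R\mathcal Hom(-,\Z_p[2d])$. For $X=\Spa(R)$ they agree with the constructible derived categories of $\Spec(R)$, compatibly with $\DD$ and with direct images along proper maps and Zariski open immersions. The perverse t-structure on $D^b_\zc(X,\Q_p)$ is bounded, ${}^pD^{\le0}$ is defined by $\dim\supp\mathcal H^i\le-i$, and ${}^pD^{\ge0}=\DD({}^pD^{\le0})$.
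\item The symbol $\cten^L$ denotes the derived $p$-completed tensor product. A morphism in a derived category is an \emph{isogeny} if its cone is killed, as an object, by a power of $p$. Exact $\Z$-linear functors preserve isogenies. A derived $p$-complete module $H$ with $H\tf=0$ is killed by a power of $p$ \cite[Tag 0CQY]{Stacks}. Hence, on bounded above derived $p$-complete complexes, $\cten^L$ preserves the maps that become isomorphisms after inverting $p$.
\item For commuting operators $a_1,\dots,a_e$ on a module $E$, we write $\Kos(a_i;E)$ for the Koszul complex in degrees $[0,e]$.
\end{enumerate}

\section{Construction of the Simpson functor}\label{s:constr}

In this section we define $\Si_X(F)$ by integrating $F$ against the universal object of the Simpson gerbe. We then prove that the result is coherent and compatible with proper pushforward.

\subsection{The Simpson gerbe}
Let $\Gh=1+\O^{\circ\circ}\subset\mathbb G_m$ be the open unit disc around $1$. The logarithm $\Gh\to\mathbb G_a$ is an \'etale surjection with kernel $\mu_{p^\infty}$. On a smooth rigid space $Y$ it therefore induces an isomorphism $R^1\nu_*\Gh\cong R^1\nu_*\O=\Omega^1_Y$, cf.\ \cite{Heu22}. So a $\Gh$-torsor $L$ on $Y_v$ has a Higgs field $\HT(L)\in H^0(Y,\Omega^1_Y)$, which vanishes if and only if $L$ is \'etale-locally trivial. We fix the sign as follows. Suppose that $L$ has a section over the $\Z_p^m$-Kummer cover of units $u_1,\dots,u_m$, on which the $i$-th standard generator acts by $c_i\in\Gh(Y)$. Then
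\begin{equation}\label{e:HT}
\HT(L)=\textstyle\sum_i\log(c_i)\dlog u_i .
\end{equation}
We write $L^+$ for the invertible $\O^+$-module on $Y_v$ associated with $L$.

\begin{definition}
The \emph{Simpson gerbe} $\PP_X$ is the \'etale $\Gh$-gerbe on $T^*X$ of v-torsors $L$ such that $-\HT(L)$ is the Liouville form. The category $D^b_\coh(T^*X,\PP_X)$ consists of the perfect complexes on $\PP_X$ on whose cohomology sheaves $\Gh$ acts by scalar multiplication.
\end{definition}

For a smooth morphism $\pi\colon Y\to X$, an $X$-morphism $Y\to\PP_X$ is thus a torsor $L$ on $Y_v$ with $\HT(L)\in H^0(Y,\pi^*\Omega^1_X)$. It lies over the morphism $-\HT(L)\colon Y\to T^*X$. The involution $\iota$ lifts to $L\mapsto L^{-1}$. The identity $df^*\PP_Z=q^*\PP_X$ holds because the two Liouville forms have the same pullback.

\begin{definition}
Let $U\subset X$ be an affinoid open and let $\pi\colon Y\to U$ be smooth with $Y$ affinoid. A $\Z_p^m$-torsor on $U$ and a continuous character $\chi\colon\Z_p^m\to\Gh(Y)$ define a $\Gh$-torsor $L_\chi$ on $Y_v$.
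\begin{enumerate}
\item A \emph{test object} is a triple $(U,Y,L)$ where $L$ is isomorphic to some $L_\chi$. The isomorphism is not part of the data. A morphism $(U',Y',L')\to(U,Y,L)$ consists of an inclusion $U'\subset U$, an $X$-morphism $g\colon Y'\to Y$ and an isomorphism $L'\cong g^*L$.
\item A test object is \emph{standard} if $Y=U\times W$ for a closed polydisc $W\subset\Gh^m$ around $1$, and $L=L_\chi$ for the tautological character $\chi$.
\item A \emph{chart} is a standard test object for the Kummer torsor of units $u_1,\dots,u_d$ such that the $\dlog u_i$ form a basis of $\Omega^1_U$.
\end{enumerate}
\end{definition}

Every test object maps to a standard one with the same $U$. By \eqref{e:HT}, the charts form an \'etale cover of $T^*X$.

For fixed $U$, the test objects form a covering sieve among all morphisms $Y\to\PP_U$ from affinoids that are smooth over $U$. Indeed, choose units $u_i$ on $U$ such that the $\dlog u_i$ generate $\Omega^1_U$. \'Etale-locally on $Y$ we can write $\HT(L)$ in the form \eqref{e:HT}, and then $L$ is \'etale-locally isomorphic to the corresponding $L_\chi$. By \'etale descent, a perfect complex on $\PP_X$ is therefore the same as a functorial family of perfect $\O(Y)$-complexes on test objects which is compatible with base change.

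\begin{definition}\label{d:S}
For $F\in D^b_\zc(X,\Z_p)$ and a test object $(U,Y,L)$, put
\[
\Si^+(F)(U,Y,L):=R\varprojlim_nR\Gamma\big(U_v,\,F_n\otimes^L_{\Z/p^n}(\pi_*L^+)/p^n\big),\qquad \Si_X(F):=\Si^+(F)\tf.
\]
Here $\pi_*$ is the \emph{underived} direct image of v-sheaves.
\end{definition}

This is a complex of $\O^+(Y)$-modules. It is functorial in $F$ and in the test object, and automorphisms of $L$ act by scalars.

\subsection{A base change lemma}
To compute $\Si^+$, we replace $\pi_*\O^+$ by a tensor product.

\begin{lemma}\label{l:bc}
Let $Y=\Spa(A)\to U=\Spa(R)$ be a smooth morphism of smooth affinoids. On affinoid perfectoid spaces $T$ over $U$, consider
\[
P(T):=\O^+(T)\cten^L_{R^+}A^+,\qquad B(T):=\O^+(Y\times_UT).
\]
Then $P\to B$ is an isogeny in the derived category of presheaves of $A^+$-modules.
\end{lemma}

\begin{proof}
\emph{Step 1: $P(T)\tf=B(T)\tf$ for each $T$.} Suppose first that $Y\to U$ is a composite of morphisms $\Spa(A_2)\to\Spa(A_1)$ of three kinds: relative closed discs, finite \'etale maps, and inclusions of the form $\{|h|\le1\}$ or $\{|h|\ge1\}$. The base changes $B_1,B_2$ of $A_1,A_2$ to $T$ are sousperfectoid, hence uniform \cite[\S6.3]{SW}. They agree with the sections of $\O$ on the v-site \cite[\S2]{HeuM}. We claim that
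\[
(B_1^+\cten^L_{A_1^+}A_2^+)\tf=B_2.
\]
This is clear for the first two kinds. For the third, $A_2$ is resolved by multiplication by $s-h$ or $1-hs$ on $A_1\langle s\rangle$. The same complex over $B_1$ resolves $B_2$, by \cite[Lemma 2.8.8]{KL}. By \S\ref{s:not}(4) we can compose these identities, which settles this case.

Every rational open immersion is a composite of inclusions of the third kind. By the local structure of smooth morphisms, a general $Y$ thus has a finite rational cover whose members and intersections are all of the above form. By Tate acyclicity on $Y$, the complex $P(T)\tf$ is then the \v Cech complex of $\O$ for the induced cover of $Y\times_UT$. This lies in degrees $\ge0$ and has $H^0=B(T)\tf$. Since $P(T)$ lies in degrees $\le0$, the assertion follows.

\emph{Step 2: each cohomology presheaf of the cone $Q$ is killed by a power of $p$.} By Step 1 and \S\ref{s:not}(4), each group $H^i(Q(T))$ has finite exponent. Suppose that for some $i$ these exponents are unbounded along a sequence $T_k$. The ring $\prod_k\O^+(T_k)$ defines an affinoid perfectoid space $T$ over $U$ that contains each $T_k$ as an open and closed subspace. So each $H^i(Q(T_k))$ is a direct summand of $H^i(Q(T))$, a contradiction.

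\emph{Step 3: reduction to a bounded complex.} The ring $R^e:=R^+\cten_{\O_C}R^+$ is topologically of finite presentation over $\O_C$, hence coherent. So $R^+$ has a resolution by finite free $R^e$-modules. As $R^e\tf$ is regular, multiplication by some $p^N$ on $R^+$ factors in $D(R^e)$ through a complex of finite free modules in degrees $[-k,0]$. Now
\[
P=(\O^+\cten_{\O_C}A^+)\otimes^L_{R^e}R^+,
\]
so multiplication by $p^N$ on $P$ factors $A^+$-linearly through a complex in degrees $\ge-k$. Since $\Hom(\tau^{<-k}P,\tau^{<-k}P)=\Hom(\tau^{<-k}P,P)$, it follows that $p^N$ kills $\tau^{<-k}P$. The cone of $\tau^{\ge-k}P\to B$ is bounded, so it is killed by a power of $p$ by Step 2.
\end{proof}

\subsection{Coherence}
We need the following known results modulo $p$.

\begin{theorem}[\cite{Zav}; for (3) see also {\cite[Theorem 1.3]{HeuP}}]\label{t:input}
\begin{enumerate}
\item An $\O_C$-algebra topologically of finite type is almost noetherian, that is, submodules of almost finitely generated modules are almost finitely generated.
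\item Let $U=\Spa(R)$ be a reduced affinoid of dimension $e$, and let $G$ be a Zariski-constructible $\mathbb F_p$-sheaf on $U$. Then $H^i(U_\et,G\otimes\O^+/p)$ is almost finitely generated over $R^+$, and it is almost zero for $i>e$.
\item For a proper morphism $f\colon Z\to X$ of rigid spaces and $G\in D^b_\zc(Z,\mathbb F_p)$, the map $Rf_*G\otimes\O^+/p\to Rf_*(G\otimes\O^+/p)$ is an almost isomorphism.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{l:nak}
Let $A$ be a reduced affinoid algebra, let $0\ne\varpi\in\mathfrak m_C$, and let $M\in D(A^+)$ be derived $p$-complete. If $H^i(M\otimes^L_{\O_C}\O_C/\varpi)$ is almost finitely generated (resp.\ almost zero), then $H^i(M)\tf$ is finitely generated over $A$ (resp.\ zero).
\end{lemma}

\begin{proof}
The submodule $H^i(M)/\varpi$ has the same property. So there is a finitely generated (resp.\ zero) submodule of $H^i(M)$ whose quotient $H$ satisfies $\varpi^{1/2}H\subset\varpi H$. The module $\varpi^{1/2}H$ is derived complete and divisible by $\varpi^{1/2}$, hence zero.
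\end{proof}

Let $(U,Y,L)$ be a test object with $U=\Spa(R)$ and $Y=\Spa(A)$, and choose an isomorphism $L\cong L_\chi$. The character $\chi$ defines \'etale local systems $\LL_{\chi,n}$ of free $A^+/p^n$-modules of rank one on $U$. Put
\[
M(F;U,Y,\chi):=R\varprojlim_nR\Gamma\big(U_\et,\,F_n\otimes^L_{\Z/p^n}(\O^+\otimes^L_{R^+}\LL_{\chi,n})\big).
\]
The site $U_\et$ has finite cohomological dimension for torsion sheaves \cite[\S2.8]{Hub}. So this complex is bounded above, and $R\Gamma(U_\et,-)$ commutes with colimits of torsion complexes. In particular, for a $U$-morphism $Y'=\Spa(A')\to Y$ we have
\begin{equation}\label{e:bc}
M(F;U,Y,\chi)\cten^L_{A^+}A'^+=M(F;U,Y',\chi).
\end{equation}

\begin{proposition}\label{p:coh}
\begin{enumerate}
\item There is a natural isogeny $M(F;U,Y,\chi)\to\Si^+(F)(U,Y,L)$.
\item The complexes $\Si_X(F)(U,Y,L)$ are perfect and compatible with base change. They define an object $\Si_X(F)\in D^b_\coh(T^*X,\PP_X)$.
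\item If $F\in{}^pD^{\le0}(X,\Q_p)$, then $\Si_X(F)\in D^{\le0}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Over the $\Z_p^m$-torsor, $L$ is trivial and its descent datum is given by $\chi$. Hence $(\pi_*L^+)/p^n=B\otimes^L_{A^+}\LL_{\chi,n}$, with $B$ as in Lemma \ref{l:bc}. By that lemma, replacing $B$ by $P$ in Definition \ref{d:S} changes the result by an isogeny. The v-sheaf $\O^+/p^n$ is the pullback of the \'etale sheaf $\O^+/p^n$. So the sheafification of $P\otimes^L_{A^+}\LL_{\chi,n}$ is the pullback of the \'etale complex $\O^+\otimes^L_{R^+}\LL_{\chi,n}$. Finally, \'etale complexes have the same cohomology on $U_\et$ and on $U_v$ \cite[\S14]{Sch17}.

(2) Suppose first that the test object is standard, and write $M:=M(F;U,U\times W,\chi)$. Since $W$ is a closed polydisc in $\Gh^m$, there is a divisor $\varpi\in\mathfrak m_C$ of $p$ with $\chi\equiv1\bmod\varpi$. Therefore
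\begin{equation}\label{e:modpi}
M\otimes^L_{\O_C}\O_C/\varpi=R\Gamma(U_\et,F_1\otimes\O^+/\varpi)\otimes_{\O_C/\varpi}\O^+(W)/\varpi .
\end{equation}
This complex is bounded. Its first factor is obtained from $R\Gamma(U_\et,F_1\otimes\O^+/p)$ by tensoring with the periodic free resolution of $\O_C/\varpi$ over $\O_C/p$. By Theorem \ref{t:input}, the cohomology of \eqref{e:modpi} is thus almost finitely generated over $A^+$. By Lemma \ref{l:nak}, the complex $M\tf$ is bounded and coherent. It is perfect because $A$ is regular.

Whenever $M\tf$ is perfect, clearing denominators in a free resolution gives a bounded above complex of finite free $A^+$-modules with a map to $M$ that is an isomorphism after inverting $p$. By \S\ref{s:not}(4), we may then drop the completion in \eqref{e:bc} after inverting $p$. As every test object maps to a standard one, this proves perfectness in general, as well as base change for all morphisms that do not change $U$.

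It remains to treat a morphism $(U',Y,L)\to(U,Y,L)$ given by an inclusion $j\colon U'=\Spa(R')\to U$. The complex $F_n$ and the sheaf $\LL_{\chi,n}$ are constant on each geometric point $\Spa(C',C'^+)\to U$. A computation on stalks therefore gives a projection formula for $j$, namely
\[
M(F;U',Y,\chi)=R\varprojlim_nR\Gamma\big(U_\et,\,F_n\otimes^L_{\Z/p^n}Rj_*(\O^+/p^n)\otimes^L_{R'^+/p^n}\LL_{\chi,n}\big).
\]
We may compute this on $U_v$, since $Rj_*$ commutes with pullback to the v-site \cite[\S16]{Sch17}. The map from $M(F;U,Y,\chi)$ is then induced by the $R'^+$-linear composite
\[
\O^+\cten^L_{R^+}R'^+\longrightarrow j_*\O^+\longrightarrow Rj_*\O^+ .
\]
The first arrow is an isogeny by Lemma \ref{l:bc}. The second is an almost isomorphism, because $T\times_UU'$ is affinoid perfectoid for strictly totally disconnected $T$. Its cone is thus unchanged by $-\otimes^L_{\O_C}\O_C/\mathfrak m_C$, so it is killed by $p$.

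(3) Over an affinoid $U$, the object $F$ is a successive extension of objects $G[k]$, where $G$ is the extension by zero of a torsion-free $\Z_p$-local system on a Zariski locally closed subspace of dimension $\le k$. The sheaf $\O^+/p$ is compatible with restriction to closed subspaces. Theorem \ref{t:input}(2), applied to the closure of the support, shows that \eqref{e:modpi} for $G$ is almost zero in degrees $>k$. Now use Lemma \ref{l:nak}.
\end{proof}

\subsection{Proper pushforward}
Let $f\colon Z\to X$ be proper with $Z$ smooth, let $G\in D^b_\zc(Z,\Z_p)$, and let $(U,Y,L)$ be a test object for $X$. For each affinoid open $V\subset f^{-1}(U)$ we get a test object $(V,Y\times_UV,L)$ for $Z$, whose map to $T^*Z$ factors through $df$. Pullback of cohomology classes and the counit $f^*Rf_*G\to G$ give a natural map
\begin{equation}\label{e:push}
\Si_X(Rf_*G)(U,Y,L)\longrightarrow R\varprojlim_V\Si_Z(G)(V,Y\times_UV,L)=R\Gamma(Y\times_XZ,\,Ldf^*\Si_Z(G)).
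\end{equation}

\begin{proposition}\label{p:push}
The map \eqref{e:push} is an isomorphism for every standard test object. Consequently $\Si_X(Rf_*G)\cong f_+\Si_Z(G)$.
\end{proposition}

\begin{proof}
By Proposition \ref{p:coh}, we can compute the target by a finite affinoid cover of $f^{-1}(U)$, and we can use the complexes $M$ on both sides. By \eqref{e:modpi}, the reduction modulo $\varpi$ of the resulting integral map is obtained from
\[
R\Gamma(U,Rf_*G_1\otimes\O^+/p)\longrightarrow R\Gamma(f^{-1}(U),G_1\otimes\O^+/p)
\]
by applying $-\otimes^L_{\O_C/p}\O^+(W)/\varpi$. It is an almost isomorphism by Theorem \ref{t:input}(3). Apply Lemma \ref{l:nak} to the cone. The last assertion follows because the charts cover $T^*X$.
\end{proof}

\subsection{The duality pairing}
Write $\mathbf 1$ for the trivial torsor. Multiplication $\pi_*L^+\otimes\pi_*(L^{-1})^+\to\pi_*\O^+$ gives a cup product
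\[
\Si_X(F)(U,Y,L)\otimes^L_A\Si_X(F')(U,Y,L^{-1})\longrightarrow\Si_X(F\otimes^LF')(U,Y,\mathbf 1).
\]
By base change from $(U,U,\mathbf 1)$, we have $\Si_X(\Q_p)(U,Y,\mathbf 1)=R\Gamma(U_v,\O)\otimes_RA$. The top cohomology of this complex is $\omega_X(U)\otimes_RA$, in degree $d$. The evaluation $F\otimes^L\DD F\to\Z_p[2d]$ therefore yields a natural pairing
\begin{equation}\label{e:pair}
\Si_X(F)(U,Y,L)\otimes^L_A\Si_X(\DD F)(U,Y,L^{-1})\longrightarrow\omega_X(U)\otimes_RA[d],
\end{equation}
that is, a morphism $\Si_X(\DD F)\to\DD\Si_X(F)$. We show in \S\ref{s:exact} that it is an isomorphism.

\section{Computations along a normal crossings divisor}\label{s:snc}

Since $\Si_X(F)$ is coherent, its properties can be checked near classical points, where every local system becomes small after a Kummer cover. We use this to make the functor explicit for extensions of local systems across a normal crossings divisor.

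\subsection{Decompletion}
\begin{setup}\label{setup}
Let $V=\Spa(R)$ with $R=C\langle x_1,\dots,x_a,x_{a+1}^{\pm1},\dots,x_e^{\pm1}\rangle$. Put $x:=x_1\cdots x_a$, and let $j$ be the inclusion of $\{x\ne0\}$. Fix $N\ge1$, and let $N_i:=N$ for $i\le a$ and $N_i:=1$ for $i>a$. Put
\[
y_i:=x_i^{1/N_i},\qquad y:=y_1\cdots y_a,\qquad R_m:=R[y_1^{1/p^m},\dots,y_e^{1/p^m}].
\]
Let $V_\infty=\Spa(R_\infty)$ be the perfectoid limit of this tower. Its Galois group $\Gamma$ over $R$ is a product of procyclic groups, with generators $\gamma_i$ given by $x_i^{1/m}\mapsto\zeta_mx_i^{1/m}$. The subgroup $\Gamma_0\cong\Z_p^e$ fixing $R_0$ is generated by the $\gamma_i^{N_i}$. We assume given:
\begin{enumerate}
\item a local system $\LL$ of free $\Z_p$-modules of rank $r$ on $\Spec(R[1/x])$, such that $\LL/p^4$ becomes trivial over $R_0[1/x]$;
\item a standard test object $(V,V\times W,L)$ such that the local system $\LL_{\chi,4}$ is trivial.
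\end{enumerate}
We put $A:=\O(V\times W)$.
\end{setup}

\begin{remark}\label{r:shrink}
Let $Z$ be the analytification of a regular scheme of finite type over an affinoid algebra. Let $D\subset Z$ be a simple normal crossings divisor and let $\LL$ be a local system on its complement, both algebraic. Fix a standard test object around a classical point $z\in Z$. Then $z$ has a neighbourhood $V$ as in Setup \ref{setup}, with $D\cap V=\{x=0\}$ and $x_1(z)=\dots=x_a(z)=0$. Indeed, by Abhyankar's lemma, conditions (1) and (2) hold over the henselian local ring at $z$ for a suitable $N$. So they hold on a small polydisc around $z$. Rescale it to have radius one, replace each coordinate $u$ that does not belong to $D$ by $1+u$, and pass to the locus where these new coordinates have absolute value one.
\end{remark}

The monodromy of $\LL/p^n$ over $R_0[1/x]$ is a $p$-group. By Abhyankar's lemma and purity, $\LL/p^n$ extends to a local system on $\Spec(R_m)$ for large $m$. So $\LL$ extends to a $\Gamma$-equivariant local system $\overline\LL$ on $V_\infty$. Put $E_\infty:=H^0(V_\infty,\overline\LL\otimes\O^+)$. The following lemma is Faltings' descent of small generalised representations. We include the proof because we need it with parameters.

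\begin{lemma}\label{l:decomp}
\begin{enumerate}
\item We have $E_\infty=E\otimes_{R_0^+}R_\infty^+$ for a $\Gamma$-stable free $R_0^+$-submodule $E$ of rank $r$, such that $\Gamma_0$ acts trivially on $E/p^3$.
\item The torsor $L$ has a section over $V_\infty\times W$ on which $\gamma_i$ acts by some $c_i\in1+p^3A^+$. Moreover, $\HT(L)=\sum_i\log(c_i)\dlog x_i$.
\end{enumerate}
If $\LL/p^5$ becomes trivial over $R_0[1/x]$, then $\Gamma_0$ acts trivially on $E/p^4$.
\end{lemma}

\begin{proof}
Suppose that $\LL/p^{k+1}$ becomes trivial over $R_0[1/x]$, where $k\ge3$, and choose a basis there. As $H^1(V_\infty,\overline\LL\otimes\O^+)$ is almost zero, $p$ times each basis vector lifts to $E_\infty$. Dividing the lifts by $p$ gives a basis of $\overline\LL\otimes\O^+$ that is $\Gamma_0$-invariant modulo $p^k$. Let $c\colon\Gamma_0\to1+p^kM_r(R_\infty^+)$ be its cocycle.

Write $R_\infty^+=R_0^+\oplus Q$, where $Q$ is the closed span of the monomials $y_1^{\alpha_1}\cdots y_e^{\alpha_e}$ with $\alpha\notin\Z^e$. On each such monomial, some generator of $\Gamma_0$ acts by a non-trivial $p$-power root of unity. So $p$ kills $H^1(\Gamma_0,Q/p^k)$. Suppose that $c=c'+p^mc''$ with $m\ge k$, where $c'$ has entries in $R_0^+$ and $c''$ has entries in $Q$. The $Q$-component of the cocycle relation says that $c''$ is an additive cocycle modulo $p^k$. Hence $pc''(\gamma)\equiv(\gamma-1)b\bmod p^k$ for some $b\in M_r(Q)$. After changing the basis by $1-p^{m-1}b$, the cocycle is congruent to $c'$ modulo $p^{m+k-2}$. Since $m+k-2>m$, this process converges. It gives a basis whose $R_0^+$-span $E$ is $\Gamma_0$-stable, with trivial action modulo $p^k$.

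We now have a decomposition
\begin{equation}\label{e:dec}
E_\infty=\widehat{\textstyle\bigoplus}_{\alpha}\,y_1^{\alpha_1}\cdots y_e^{\alpha_e}E,\qquad\alpha\in(\Z\tf\cap[0,1))^e .
\end{equation}
If $\alpha_i\ne0$, then $\gamma_i^{N_i}-1$ acts on the summand as $\zeta-1$ times an automorphism, for a $p$-power root of unity $\zeta\ne1$. So $E$ is the set of $v\in E_\infty$ with $(\gamma_i^{N_i}-1)^nv\in p^{3n}E_\infty$ for all $i$ and $n$. As $\Gamma$ is commutative, it preserves $E$.

For (2), run the same argument for the local systems defined by $\chi$, with $N=1$ and with all rings replaced by their completed tensor products with $\O^+(W)$. The formula for $\HT(L)$ holds by \eqref{e:HT} on the open subspace where all $|x_i|=1$. Hence it holds everywhere.
\end{proof}

\subsection{The logarithmic Dolbeault complex}
Let $E^\vee:=\Hom_{R_0^+}(E,R_0^+)$, which is the module that Lemma \ref{l:decomp} attaches to $\LL^\vee$. Recall that $\DD(j_!\LL)=Rj_*\LL^\vee[2e]$.

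\begin{proposition}\label{p:snc}
In Setup \ref{setup} we have
\begin{align*}
\Si_V(j_!\LL)(V,V\times W,L)&\cong\Kos(c_i\gamma_i-1;\ yE\otimes_{R^+}A),\\
\Si_V(Rj_*\LL^\vee)(V,V\times W,L^{-1})&\cong\Kos(c_i^{-1}\gamma_i-1;\ E^\vee\otimes_{R^+}A).
\end{align*}
On this test object, the pairing \eqref{e:pair} for $F=j_!\LL$ is perfect.
\end{proposition}

\begin{proof}
Let $g_m\colon\Spec(R_m)\to\Spec(R)$ be the projection and let $j_m$ be the base change of $j$. Modulo $p^n$ we have
\[
j_!\LL=R\Gamma(\Gamma,\varinjlim_mg_{m*}j_{m!}\LL),\qquad Rj_*\LL^\vee=R\Gamma(\Gamma,\varinjlim_mg_{m*}\overline\LL{}^\vee).
\]
The first identity is clear on stalks. By Hochschild--Serre, the second holds with $Rj_{m*}\LL^\vee$ in place of $\overline\LL{}^\vee$. For $k>0$, the sheaf $R^kj_{m*}\LL^\vee$ is generated by $\overline\LL{}^\vee$ and $k$-fold products of the Kummer classes of the $y_i^{1/p^m}$. The transition maps multiply these classes by $p$, so the higher direct images vanish in the colimit.

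We insert these identities into the definition of the complexes $M$. The cohomology of $\overline\LL\otimes\O^+/p^n$ on $V_\infty$ is almost $E_\infty/p^n$, placed in degree $0$, and similarly for $\overline\LL{}^\vee$. The extension by zero is resolved by the restrictions of $\overline\LL$ to the closed subspaces $\{x_i=0\text{ for }i\in I\}$ of $V_\infty$, for $I\subset\{1,\dots,a\}$. These are affinoid perfectoid. So the cohomology of the extension by zero is almost $JE_\infty/p^n$, where $J\subset R_\infty^+$ is the closed span of the monomials with $\alpha_1,\dots,\alpha_a>0$. By Lemma \ref{l:decomp}(2), twisting by $\chi$ multiplies $\gamma_i$ by $c_i$. Continuous $\Gamma$-cohomology is computed by the Koszul complex. Up to isogeny, the complex $M$ for $j_!\LL$ is therefore
\[
\Kos(c_i\gamma_i-1;\ JE_\infty\cten_{R^+}A^+).
\]
The module $JE_\infty$ decomposes as in \eqref{e:dec}, except that $\alpha_i\in(0,1]$ for $i\le a$. If $\alpha_i\notin\Z$, then $(c_i\gamma_i)^{N_i}-1$ acts on the summand as $\zeta-1$ times an automorphism. This operator is null-homotopic on the Koszul complex of the summand, which is thus killed by $p$. After inverting $p$, only the summand $yE$ remains. This proves the first formula, and the second follows in the same way.

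The pairing \eqref{e:pair} is induced by $j_!\LL\otimes Rj_*\LL^\vee\to j_!\Z_p\to\Z_p$. The first arrow is determined by its restriction to $\{x\ne0\}$, so it comes from the evident pairing on the tower. On our complexes it is therefore the cup product in $\Gamma$-cohomology for $yE\otimes E^\vee\to yR_0^+$. The top cohomology $H^e(\Gamma,yR_0)$ is the module of coinvariants, which is $xR$. The resulting $R$-bilinear pairing
\[
yE\tf\times E^\vee\tf\longrightarrow xR
\]
is perfect, because the monomials $y_i^k$ with $1\le k\le N$ are dual to the monomials $y_i^{N-k}$. By self-duality of the Koszul complex, we get a perfect pairing with values in $xA[-e]$.

It remains to see that $j_!\Z_p\to\Z_p$ induces an isomorphism $xR\to H^e(V_v,\O)=\omega_V(V)$. This map is $R$-linear. Restricting to the subspace where all $|x_i|=1$ shows that it is multiplication by $\pm\dlog x_1\wedge\dots\wedge\dlog x_e$. It is therefore an isomorphism.
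\end{proof}

We put
\[
\theta_i:=\tfrac1{N_i}\log(\gamma_i^{N_i})\in\mathrm{End}_{R_0}(E\tf),\qquad\xi_i:=-\log c_i\in A.
\]
Then $\theta=\sum_i\theta_i\dlog x_i$ is a logarithmic Higgs field, and the map $V\times W\to T^*V$ is given by the form $\sum_i\xi_i\dlog x_i$.

\begin{example}\label{ex:lisse}
Let $a=0$. Then $(E\tf,\theta)$ is the Higgs bundle attached to $\LL$ by the local $p$-adic Simpson correspondence. The operators $c_i\gamma_i-1$ and $\log(c_i\gamma_i)=\theta_i-\xi_i$ differ by automorphisms that commute with all of them. So on $V\times W$ we have
\[
\Si_V(\LL[e])\cong\Kos(\theta_i-\xi_i;\ E\otimes_{R^+}A)[e].
\]
On a chart, this is the standard resolution of the spectral sheaf of $(E\tf,\theta)$. Together with Remark \ref{r:shrink}, this proves Theorem \ref{t:A}(1).

It also shows that $\Si_V(\LL)\ne0$ if $r>0$. Indeed, shrink $V$ until $\LL/p^5$ is trivial, and take the chart given by the $x_i$ and by $W=\{\chi\equiv1\bmod p^4\}$. Its image $\{|\xi_i|\le|p^4|\}$ contains the support of the spectral sheaf.
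\end{example}

\subsection{Isotropy of spectral varieties}
Let $\sigma$ be the symplectic form on a cotangent bundle. We call a Zariski closed subset \emph{isotropic} if $\sigma$ pulls back to zero along every morphism from a smooth rigid space into it. An isotropic subset has at most half the dimension of the cotangent bundle.

We will use the following observation. By generic smoothness, a proper surjection onto a connected smooth rigid space has a section over some non-empty open subspace, and a differential form that vanishes there vanishes everywhere. Applying this to base changes of a resolution of singularities, we see that a Zariski closed subset is isotropic as soon as $\sigma$ vanishes on a dense smooth Zariski open subset of it.

\begin{proposition}\label{p:lag}
In Setup \ref{setup} with $a=0$, the spectral variety of $(E\tf,\theta)$ is isotropic.
\end{proposition}

\begin{proof}
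Let $\mathbb B:=\mathbb B^+_{\mathrm{dR}}/\mathrm{Fil}^2$ and $\tau:=[\varepsilon]-1$, where $\varepsilon=(\zeta_{p^n})_n$. Then $\tau$ generates the kernel of $\mathbb B\to\O$, and $\tau^2=0$. Let $\widetilde R\subset\mathbb B(V_\infty)$ be the ring of convergent Laurent series in the $[x_i^\flat]$ over $B^+_{\mathrm{dR}}(C)/\tau^2$. It is a square-zero extension of $R$ by $\tau R$, and $\gamma_i$ acts on it as $1+\tau\partial_i$, where $\partial_i=x_i\partial/\partial x_i$.

Fix a basis of $E$, and let $g_i=\exp(\theta_i)\in\mathrm{GL}_r(R)$ be the matrix of $\gamma_i$. As $H^1(V_\infty,\LL\otimes\O)=0$, this basis lifts to a basis of the $\mathbb B(V_\infty)$-module $H^0(V_\infty,\LL\otimes\mathbb B)$. Choose lifts $G_i$ of $g_i$ to $\widetilde R$. Then $\gamma_i$ acts on the lifted basis by $G_i+\tau H_i$ with $H_i\in M_r(R_\infty)$. Write $[G_i,G_k]=\tau b_{ik}$ with $b_{ik}\in M_r(R)$. The relation $\gamma_i\gamma_k=\gamma_k\gamma_i$ says that
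\[
b_{ik}+g_i\partial_ig_k-g_k\partial_kg_i+g_i\gamma_i(H_k)-H_kg_i-g_k\gamma_k(H_i)+H_ig_k=0 .
\]
Apply the $\Gamma$-invariant $R$-linear projection $R_\infty\to R$, and let $h_i$ be the image of $H_i$. We get
\[
b_{ik}+g_i\partial_ig_k-g_k\partial_kg_i+[g_i,h_k]-[g_k,h_i]=0 .
\]
Let $K$ be the fraction field of $R$. The localisation of $\widetilde R$ at its minimal prime is an artinian local $\Q$-algebra, so it has a coefficient field $K$. Writing $G_i=g_i+\tau h_i'$ in this ring gives $b_{ik}=[g_i,h_k']-[g_k,h_i']$.

Let $\varphi\in M_r(R)$ commute with all $\theta_i$. Multiply the last displayed equation by $\varphi g_i^{-1}g_k^{-1}$ and take traces. All commutators drop out. The exponential series gives $\tr(\varphi g_k^{-1}\partial_ig_k)=\tr(\varphi\,\partial_i\theta_k)$, and so
\[
\tr(\varphi\,\partial_i\theta_k)=\tr(\varphi\,\partial_k\theta_i).
\]
By linearity, this holds for all $\varphi\in M_r(\overline K)$ that commute with the $\theta_i$. Take for $\varphi$ the projector onto a joint generalised eigenspace, of dimension $m$ and with eigenvalues $(a_1,\dots,a_e)\in\overline K{}^e$. Differentiating $\varphi^2=\varphi$ shows that $\partial_i\varphi$ exchanges the image and the kernel of $\varphi$, so $\tr((\partial_i\varphi)\theta_k)=0$. Hence $\tr(\varphi\,\partial_i\theta_k)=\partial_i\tr(\varphi\theta_k)=m\,\partial_ia_k$. It follows that $\sum_ka_k\dlog x_k$ is closed.

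Since $E\tf$ is free, each irreducible component of the spectral variety dominates $\Spec(R)$. We have just shown that the Liouville form is closed at its generic point.
\end{proof}

\section{Duality and the proof of t-exactness}\label{s:exact}

We now pass from the normal crossings case to the general one by resolution of singularities.

\subsection{Supports}
\begin{lemma}\label{l:dev}
Let $X=\Spa(R)$. Then $D^b_\zc(X,\Q_p)$ is generated as a triangulated category by objects $Rf_*j_!\LL$ of the following form. The morphism $f\colon Z\to X$ comes from a connected regular projective $R$-scheme, $j$ is the inclusion of the complement of a simple normal crossings divisor $D$, the map $f\circ j$ is an immersion, and $\LL$ is an algebraic local system of free $\Z_p$-modules. The same holds for a projective variety $X$.
\end{lemma}

\begin{proof}
By \S\ref{s:not}(3) we may work with schemes. The category is generated by the extensions by zero of torsion-free local systems on connected regular locally closed subschemes. Resolve the closure of such a subscheme together with its boundary.
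\end{proof}

\begin{proposition}\label{p:iso}
For every $F\in D^b_\zc(X,\Q_p)$, the support of $\Si_X(F)$ is isotropic. In particular, it has dimension $\le d$.
\end{proposition}

\begin{proof}
We may assume that $X$ is affinoid and that $F=Rf_*j_!\LL$ as in Lemma \ref{l:dev}. By Proposition \ref{p:push}, the support is contained in $q(df^{-1}(\supp\Si_Z(j_!\LL)))$. The map $q$ is proper and $q^*\sigma_X=df^*\sigma_Z$. By the observation preceding Proposition \ref{p:lag}, it is thus enough to show that $\supp\Si_Z(j_!\LL)$ is isotropic.

Let $T$ be a connected smooth rigid space mapping to this support. We may replace $T$ by any non-empty open subspace, so we may assume that it maps to a single stratum of $(Z,D)$. By Remark \ref{r:shrink}, we may further assume that $T\to T^*Z$ lifts to a chart $V\times W$ as in Setup \ref{setup}, and that $T$ lies over the torus $V':=\{x_1=\dots=x_a=0\}\subset V$. The Liouville form then pulls back to $\sum_{i>a}\xi_i\dlog x_i$ on $T$. This is the pullback of the Liouville form of $T^*V'$ along the map $T\to T^*V'$ given by $(\xi_i)_{i>a}$.

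By Proposition \ref{p:snc}, at each classical point of $T$ the operators $c_i\gamma_i$ have a common fixed vector in the fibre of $yE\otimes_{R^+}A$. Put $E':=E/(y_1,\dots,y_a)$. Compatibly with the $\gamma_i$ for $i>a$, this fibre is a successive extension of copies of the fibre of $E'\tf$. So $T\to T^*V'$ lands in the spectral variety of $(E'\tf,(\theta_i)_{i>a})$. Finally, the restriction of $\overline\LL$ to the toric cover of $V'$ descends to a local system on $V'$ by means of $\gamma_{a+1},\dots,\gamma_e$, and $E'$ is the module that Lemma \ref{l:decomp} attaches to it. We conclude by Proposition \ref{p:lag}.
\end{proof}

\subsection{Duality}
The next result completes the proof of Theorem \ref{t:A}.

\begin{proposition}\label{p:dual}
The morphism $\Si_X(\DD F)\to\DD\Si_X(F)$ is an isomorphism.
\end{proposition}

\begin{proof}
We may assume that $X$ is affinoid and that $F=Rf_*G$ with $G=j_!\LL$ as in Lemma \ref{l:dev}. Put $e=\dim Z$. The statement holds for $G$ on $Z$: the cone is coherent, and it vanishes near every classical point by Remark \ref{r:shrink} and Proposition \ref{p:snc}.

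By absolute purity \cite[Exp.~XVI]{ILO}, on the underlying schemes there is an isomorphism $\Z_p[2e]\cong f^!\Z_p[2d]$. It is unique up to $\Z_p^\times$. Let $\mathrm{Tr}\colon Rf_*\Z_p[2e]\to\Z_p[2d]$ be its adjoint. Then $\DD F\cong Rf_*\DD G$, and the evaluation pairing for $F$ is the composite of the cup product, the evaluation pairing for $G$, and $\mathrm{Tr}$.

Let $K_Z$ be the coherent complex $R\nu_*\O$ on $Z$, and define $K_X$ likewise. Proposition \ref{p:push}, applied to the test objects $(U,U,\mathbf 1)$, shows that $\mathrm{Tr}$ induces a map
\[
t\colon Rf_*K_Z[2e]\longrightarrow K_X[2d]\longrightarrow\omega_X[d].
\]
By GAGA and Grothendieck duality for $f$, we have
\[
\Hom(Rf_*K_Z[2e],\omega_X[d])=\Hom(K_Z[2e],\omega_Z[e])=\Hom(\omega_Z,\omega_Z)=\O(Z).
\]
The second equality holds because $K_Z\in D^{\le e}$ and $\mathcal H^e(K_Z)=\omega_Z$. Let $h\in\O(Z)$ correspond to $t$.

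The maps \eqref{e:push} are defined by pullback, so they respect cup products. On a chart $U\times W$, the pairing \eqref{e:pair} for $F$ is therefore obtained from the one for $G$ on $f^{-1}(U)\times W$ by multiplying with $h$, taking cohomology, and applying the coherent trace. If $h$ is a unit, it is perfect by Grothendieck duality.

To see that $h$ is a unit, note that its formation commutes with restriction to affinoid opens of $X$. Near a classical point of $f(Z\setminus D)$, the map $f$ is a closed immersion. There, up to $\Z_p^\times$, the map $\mathrm{Tr}$ is the Gysin map given by the product of the Kummer classes of local equations of $Z$. Completing these equations to a system of coordinates identifies a small neighbourhood with an open part of a linear embedding $\mathbb P^e\subset\mathbb P^d$. For this embedding, the same construction gives a global function on $\mathbb P^e$, which is a constant. This constant is not zero, because on global cohomology $t$ induces the isomorphism
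\[
H^{2e}(\mathbb P^e,\Q_p)\otimes C\xrightarrow{\ \sim\ }H^{2d}(\mathbb P^d,\Q_p)\otimes C\xrightarrow{\ \sim\ }H^d(\mathbb P^d,\omega).
\]
So $h$ is a non-zero constant on a non-empty open subspace of $Z$. As $Z$ is smooth and connected, the same holds on all of $Z$.
\end{proof}

\subsection{Perverse sheaves}
\begin{proof}[Proof of Theorem \ref{t:B}]
Right t-exactness is Proposition \ref{p:coh}(3). Let $F\in{}^pD^{\ge0}$. Then $M:=\Si_X(\DD F)$ lies in $D^{\le0}$. By Proposition \ref{p:iso}, its cohomology sheaves have support of codimension $\ge d$ in the smooth space $T^*X$. For such sheaves, $\mathcal Ext^i(-,\O)$ vanishes for $i<d$. So $\DD M\in D^{\ge0}$, and $\DD M=\Si_X(F)$ by Proposition \ref{p:dual}. This proves t-exactness.

If $F$ is perverse, then $\Si_X(F)$ and $\DD\Si_X(F)$ are both sheaves. So $\mathcal Ext^i(\Si_X(F),\O)=0$ for $i\ne d$, which means that $\Si_X(F)$ is Cohen--Macaulay of pure dimension $d$ or zero. Its support is isotropic, hence Lagrangian.

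Suppose that $F$ is perverse and non-zero. On a suitable affinoid open, we have $F=i_*\LL[e]$ for a closed immersion $i$ of a smooth subspace of dimension $e$ and a non-zero local system $\LL$. For $i$, the map $q$ is a closed immersion and $di$ is smooth and surjective. Proposition \ref{p:push} and Example \ref{ex:lisse} now give $\Si_X(F)\ne0$. Together with t-exactness, this shows that $\Si_X$ is conservative, and that it is faithful on perverse sheaves.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:C}]
Part (1) follows from Theorems \ref{t:A}(2) and \ref{t:B}.

In (2), the left hand side means $(R\varprojlim_nR\Gamma(X_\et,F_n\otimes^L(\O_C/p^n)(\chi)))\tf$. The right hand side is computed by the complexes $M(F;U,U,\chi)$ for a finite affinoid cover of $X$. There is a natural map between the integral complexes. Modulo a divisor $\varpi\in\mathfrak m_C$ of $p$ with $\chi\equiv1$, it is an almost isomorphism by Theorem \ref{t:input}(3). Lemma \ref{l:nak} gives the comparison.

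If $F$ is perverse, then $L\xi^*\Si_X(F)$ lies in $D^{\le0}$ and has support of dimension $\le k$. So its cohomology vanishes in degrees $>k$. By Proposition \ref{p:dual}, its Serre dual is the corresponding complex for $\DD F$ and $\chi^{-1}$, which has the same support. This gives the vanishing in degrees $<-k$.
\end{proof}

\begin{example}
Let $X$ be an abeloid variety and let $F$ be perverse. Then $T^*X=X\times H^0(X,\Omega^1)$, and the support of $\Si_X(F)$ is proper over the second factor. As it has dimension $\le d$, its fibres are finite outside a nowhere dense Zariski closed subset. By the Hodge--Tate sequence, the map $\chi\mapsto\xi$ from the space of characters $T_pX\to\Gh$ to $H^0(X,\Omega^1)$ is smooth and surjective. So $H^i(X,F\otimes\chi)=0$ for all $i\ne0$ and all $\chi$ outside a nowhere dense Zariski closed subset. This is the analogue for abeloid varieties of the generic vanishing theorem of \cite{KW,BSS}.
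\end{example}

\section{The spectral cycle}\label{s:cycle}

In this section we prove Theorem \ref{t:D}. Let $X$ be a smooth projective variety. For $M\in D^b_\coh(T^*X,\PP_X)$ with support of dimension $\le d$, let $\cyc(M)$ be the alternating sum of the $d$-dimensional cycles of the sheaves $\mathcal H^i(M)$. This makes sense because multiplicities can be computed \'etale-locally. By definition, $\Lambda(F)=\cyc(\Si_X(F))$.

For an algebraic cycle $\Lambda$ on a vector bundle, take the closure over $\mathbb A^1$ of the family $(t\Lambda)_{t\ne0}$, and let $\spe(\Lambda)$ be its fibre at $0$. This is the limit in Theorem \ref{t:D}. We use refined Gysin maps as in \cite{Ful}.

\subsection{The normal crossings case}
Let $Z$ be a connected smooth projective variety of dimension $e$, with a simple normal crossings divisor $D$. Let $\LL$ be a local system of rank $r$ on $Z\setminus D$, and let $\rho\colon T^*Z\to T^*Z(\log D)$ be the natural map.

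\begin{lemma}\label{l:cyclog}
There is an effective algebraic $e$-cycle $\Sigma$ on $T^*Z(\log D)$, finite of degree $r$ over $Z$, such that $\supp\Si_Z(j_!\LL)=\rho^{-1}|\Sigma|$ and $\Lambda(j_!\LL[e])=\rho^!\Sigma$.
\end{lemma}

\begin{proof}
The local system $\LL$ extends to the Kummer \'etale site of $(Z,D)$, cf.\ \cite{DLLZ}. By geometric Sen theory \cite{RC22}, its tensor product with the completed structure sheaf carries a canonical logarithmic Higgs field. This field commutes with pullback, and on toric charts it is given by the Lie algebra action. So in Setup \ref{setup} it is the field $\theta$ defined there. The coefficients of its characteristic polynomial are global sections of $\mathrm{Sym}^i\,\Omega^1_Z(\log D)$, and they are algebraic by GAGA. Its joint eigenvalues, counted with multiplicities, therefore form an algebraic cycle $\Sigma$, finite of degree $r$ over $Z$.

We check the two identities on a chart as in Setup \ref{setup}. Let $\Delta\subset\mathbb G_m^e$ be the subgroup defined by $|g_i^{N_i}-1|\le|p^3|$. The map
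\[
\ell\colon V\times\Delta\longrightarrow T^*V(\log D),\qquad g\longmapsto\textstyle\sum_i\log(g_i)\dlog x_i,
\]
is a $\mu_N^a$-torsor over an open subspace. The operators $\gamma_i$ make the $R$-module $yE\tf$ into a coherent sheaf $\mathcal E$ on $V\times\Delta$ that is finite and flat over $V$. As $R_0$ has degree $N^a$ over $R$, its cycle satisfies $\ell_*[\mathcal E]=N^a\Sigma$. Over $\{x\ne0\}$, multiplication by $y_i$ is an automorphism of $yE\tf$ that rescales $\gamma_i$ by $\zeta_{N_i}$. So $[\mathcal E]$ is invariant under $\mu_N^a$. It follows that $[\mathcal E]=\ell^*\Sigma$.

By Proposition \ref{p:snc}, the complex $\Si_Z(j_!\LL[e])$ on $V\times W$ is the derived pullback of $\mathcal E$ along $(c_i^{-1})_i\colon V\times W\to V\times\Delta$. The composite of this map with $\ell$ is the composite of the \'etale map $V\times W\to T^*V$ with $\rho$. This gives the statement on supports. By Proposition \ref{p:iso}, the set $\rho^{-1}|\Sigma|$ has the expected dimension $e$. The statement on cycles is now Serre's Tor formula.
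\end{proof}

\subsection{Direct images of cycles}
\begin{lemma}\label{l:cycpush}
Let $f\colon Z\to X$ be a morphism of smooth projective varieties. Let $M$ be a twisted coherent sheaf on $T^*Z$ whose support is algebraic and isotropic. Then $\cyc(f_+M)=q_*df^!\cyc(M)$.
\end{lemma}

\begin{proof}
Put $Z':=Z\times_XT^*X$ and $B:=df^{-1}(\supp M)\subset Z'$. The set $q(B)$ is isotropic, so the right hand side is a well-defined $d$-cycle. Factor $df$ as a section $s$ of the rank $e$ vector bundle $N:=T^*Z\times_XT^*X$ over $Z'$, followed by the smooth projection $\mathrm{pr}\colon N\to T^*Z$. Let $I$ be the ideal of $s$. The pieces of the graded module $\mathrm{gr}_I(\mathrm{pr}^*M)$ are coherent sheaves on $Z'$, twisted by $df^*\PP_Z=q^*\PP_X$.

It is enough to prove the identity after flat pullback to $\Spec(A)$, for each chart $\Spa(A)$ of $T^*X$. Over a chart the twist is trivialised, and $Z'_A$ is projective over $A$. By GAGA, $\mathrm{gr}_I(\mathrm{pr}^*M)$ defines an algebraic coherent sheaf $M_0$ on the normal bundle $N_A$ of $s$, supported over $B_A$. The $(e+d)$-dimensional cycle of $M_0$ is the specialisation of $\mathrm{pr}^*\cyc(M)$ to the normal bundle. Indeed, this is a local statement, and locally $M$ is an ordinary coherent sheaf. By the definition of the Gysin map, intersecting this cycle with the zero section gives $df^!\cyc(M)$.

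Filter the Koszul complex that computes $Ls^*\mathrm{pr}^*M$ by the powers of $I$. The spectral sequence converges by the Artin--Rees lemma. It shows that $Ldf^*M$ and the derived restriction of $M_0$ to the zero section have the same class in $G_0(B_A)$. Restriction to the zero section is inverse to flat pullback, both on $G_0$ and on Chow groups. Hence this class agrees with $df^!\cyc(M)$ modulo classes of sheaves whose support has dimension $<d$. Those classes do not contribute to the $d$-cycle of the direct image under $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:D}]
Both $\Lambda$ and $\CC$ are additive in triangles. By Lemma \ref{l:dev}, we may assume that $F=Rf_*G$ with $G=j_!\LL[e]$, which is perverse. Proposition \ref{p:push} and Lemmas \ref{l:cyclog} and \ref{l:cycpush} give
\[
\Lambda(F)=q_*df^!\rho^!\Sigma,
\]
which is algebraic. As $\Sigma$ is finite of degree $r$ over $Z$, the cycle $\spe(\Sigma)$ is $r$ times the zero section. The preimage of the zero section under $\rho$ is the reduced union of the conormal bundles of the closed strata $D_I$ of $(Z,D)$. Hence
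\[
\rho^!\spe(\Sigma)=r\textstyle\sum_I[T^*_{D_I}Z]=\CC(G).
\]
The maps $\rho$, $df$ and $q$ commute with scaling, and Gysin maps and proper pushforward commute with specialisation \cite[\S10.1]{Ful}. All fibres over $\mathbb A^1$ of the supports of the resulting families in $T^*Z$ and $T^*X$ are isotropic, including the fibres at $0$. So for dimension reasons we obtain an identity of cycles
\[
\spe(\Lambda(F))=q_*df^!\CC(G).
\]
The right hand side is $\CC(Rf_*G)$, by the direct image formula in characteristic zero \cite[\S9.4]{KS}.

Finally, let $F$ be perverse. Then $\Lambda(F)$ is effective, with support $\supp\Si_X(F)$. This support is finite over $X$ if and only if its closure in the projective completion of $T^*X$ misses the divisor at infinity. Equivalently, $\spe(\Lambda(F))=\CC(F)$ is supported on the zero section, which holds exactly when $F$ is a shifted local system.
\end{proof}

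\end{document}
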